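# THE $p$-ADIC RIEMANN HYPOTHESIS FOR HILBERT–BLUMENTHAL FAMILIES

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Wan's proof of Dwork's conjecture [21, 22, 23] shows that the unit root L-function of a family of varieties over a finite field is $p$-adic meromorphic. The next problem is to locate its zeros and poles, and Wan singled out two forms of it. The first, his $p$-adic Riemann hypothesis, asks that the slopes have bounded denominators ([20, Conjecture 2.9], [21, Conjecture 1.3]). The second, modelled on the Gouvêa–Mazur conjecture, asks how quickly the slopes for the $k$-th power of the unit root stabilize as $k$ varies $p$-adically [23, Theorem 1.4]. We treat both problems for the universal Hilbert–Blumenthal families. These have base varieties of every dimension, and they include the elliptic family.

Let $F$ be a totally real field of degree $d$, and let $p\ge 11$ be a prime which splits completely in $F$. Let $\mathcal X/\mathbf F_p$ be the moduli scheme of Hilbert–Blumenthal abelian varieties with a fixed polarization module and $\mu_N$-level structure, where $N\ge4$ is prime to $p$. On the ordinary locus, the product of the $d$ unit roots defines a character $\rho$ of the fundamental group. It is the rank one unit root part of the middle crystalline cohomology of the family. Put
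$$L(\rho^k,T)=\prod_{x\in \mathcal X^{\rm ord}}\bigl(1-\rho(\mathrm{Frob}_x)^kT^{\deg x}\bigr)^{-1}.$$
Let $v$ be the valuation with $v(p)=1$. The slope of a zero or pole is the valuation of its reciprocal. Our main result is the following.

**Theorem 1.1.** *For every integer $k$, all zeros and poles of $L(\rho^k,T)$ lie in a single finite extension of $\mathbf Q_p$. In particular, their slopes have bounded denominators. More precisely, there is a constant $C$ depending only on $\mathcal X$ such that a zero or pole of slope $s$ has degree at most*
$$C\min\{|k|+1,\ \log(s+2)\}^{2d}$$
*over $\mathbf Q_p$.*

Let $d_s(k)$ be the number of zeros minus the number of poles of slope $s$.

**Theorem 1.2.** *There is a constant $C$ depending only on $\mathcal X$ such that, if*
$$k_1\equiv k_2 \pmod{(p-1)p^m},\qquad m\ge C(s+1)\log^{2d}(s+2),$$
*then $d_t(k_1)=d_t(k_2)$ for all $0\le t\le s$.*

For comparison, the bound in [23, Theorem 1.4] is a polynomial in $s$ whose degree is the dimension of the base plus the rank of the ambient module. For the elliptic family, the bound in [19] is quadratic.

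Both theorems come from results on automorphic forms. Let $B$ be a totally definite quaternion algebra over $F$, split above $p$, and fix a tame level. The overconvergent forms on $B$ carry commuting operators $U_1,\dots,U_d$, one for each prime above $p$. Put $U=U_1\cdots U_d$. An *eigensystem* is a joint eigenvalue $(\lambda_1,\dots,\lambda_d)$ with all $\lambda_i\neq0$, counted with the dimension of its generalized eigenspace.

**Theorem 1.3.** *There is a constant $C$ such that, in each weight $(k_1,\dots,k_d)\in\mathbf Z^d$, the number of eigensystems with $(v(\lambda_1),\dots,v(\lambda_d))$ in any given unit cube is at most $C\prod_i(|k_i|+1)$. Consequently, the Hecke eigenvalues of all finite slope eigenforms of that weight lie in one finite extension of $\mathbf Q_p$.*

**Theorem 1.4.** *There is a constant $C$ with the following properties. Let $h\ge2$ and let $\kappa$ be a $\mathbf Z_p$-weight, for example an integer weight. Every eigenvalue of $U$ of weight $\kappa$ and slope at most $h$ has degree at most $C\log^dh$ over $\mathbf Q_p$. The slopes of $U$ which are at most $h$, with their multiplicities, are constant on the polydisc of radius $p^{-Ch\log^dh}$ about $\kappa$.*

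*Remark 1.5.* Wan's conjecture asks in addition for a bound on denominators which is independent of $k$. We do not prove this: the bound we obtain uniformly in $k$ is a power of $\log s$. The original Gouvêa–Mazur bound is false in general [5], and we do not decide whether a linear bound holds. When $d$ is even, the exponent $2d$ in Theorems 1.1 and 1.2 may be replaced by $d$.

The closest earlier work, and our principal input, is the theorem of Liu, Truong, Xiao and Zhao [13, 14] on the ghost conjecture of Bergdall and Pollack [1]. It determines the slopes when the residual representation is reducible and very generic at $p$. With Ren's work [17], it gives a form of the Gouvêa–Mazur conjecture for those representations. See [24] for non-generic cases and [2] for the dependence of slopes on the residual representation. A unit root L-function involves all residual representations of a given level. These include the locally irreducible ones, whose slopes depend on global data. Theorems 1.3 and 1.4 make no hypothesis on residual representations. We also mention the explicit determination of the slopes for $p=2$, level one and weight zero in [6], and the results of [15, 18] near the boundary of weight space. Our use of theta and Atkin–Lehner operators near the boundary is borrowed from [15].

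The idea of the proof is to use the known slopes as barriers for the unknown ones. At a generic weight, a $U_p$-eigenvalue determines the local residual representation up to twist. Spectral curves with different local residual representations therefore cannot meet there. Using CM forms, we construct infinitely many spectral curves which run along one slope of the ghost series, in different residue classes. An eigenvalue which crossed that slope would have to meet almost all of them. So no eigenvalue crosses it, and the eigenvalues between two barriers can be counted near the boundary of weight space.

Section 2 collects facts about overconvergent forms. Section 3 constructs the CM families and shows that the ghost series has many simple slopes. The barrier argument is in Section 4. Theorems 1.3 and 1.4 are proved in Sections 5 and 6, and we return to L-functions in Section 7.

## 2. Overconvergent forms

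Analytic spaces are Berkovich spaces over $\mathbf C_p$. The functions we use are defined over finite extensions of $\mathbf Q_p$, and a *weight* is a $\overline{\mathbf Q}_p$-point. Implied constants depend only on $p$, $B$ and the tame level. Write $x=p^{v(x)}\omega(x)\langle x\rangle$ for $x\in\mathbf Q_p^\times$, where $\omega$ is the Teichmüller character.

Fix $2\le k_0\le p$. The characters $\kappa$ of $\mathbf Z_p^\times$ equal to $\omega^{k_0}$ on $\mu_{p-1}$ form a disc with coordinate $w=\kappa(\exp p)\exp(-2p)-1$. We work on the subdisc $W=\{v(w)>1/p\}$. The *$\mathbf Z_p$-weights* are the points $w_t$, $t\in\mathbf Z_p$, given by $\omega^{k_0}\langle x\rangle^{k_0+(p-1)t}$. They satisfy
$$v(w_t-w_{t'})=1+v(t-t').$$
A weight is *generic* if $\log(1+w)\notin p\mathbf Z_p$. The non-generic weights form a compact subset of $W$. We choose such a disc $W_i$ for each prime $\mathfrak p_i$ above $p$. There are only finitely many choices.

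Let $I\subset\prod_i\mathrm{GL}_2(\mathbf Z_p)$ be the group of matrices which are upper triangular modulo $p^2$. For $\kappa\in\prod W_i$, put $\nu_i(x)=\kappa_i(x)x^{-2}$. Tuples $\gamma$ of integral matrices with nonzero determinants, $p^2\mid c_i$ and $p\nmid d_i$ act on the Tate algebra in $z_1,\dots,z_d$ by
$$(f|\gamma)(z)=\prod_i\nu_i(c_iz_i+d_i)\,\nu_i\bigl(\langle\det\gamma_i\rangle^{-1/2}\bigr)\cdot f(\gamma z).$$
Let $S_\kappa$ be the space of functions $\varphi$ on $B^\times\backslash B_f^\times$, with values in this algebra, such that $\varphi(gu)=\varphi(g)|u_p$ for $u\in K^pI$. Here $K^p$ is the tame level. With all matrices placed at $\mathfrak p_i$, put
$$U_i\varphi(g)=\sum_{l=0}^{p-1}\varphi(gu_l^{-1})|u_l,\qquad u_l=\begin{pmatrix}p&0\\p^2l&1\end{pmatrix},\qquad S_i\varphi(g)=\varphi(gp^{-1}).$$
These operators commute and have norm at most one. The $S_i$ have finite order, and $U$ is compact. The spaces vary in Banach families, which have slope decompositions locally on weight space [4]. We include the eigenvalue $s_i$ of $S_i$ in the data of an eigensystem, and we put $X_i=\lambda_i/\sqrt{s_i}$. The choice of square root will not matter.

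Each eigensystem extends to a system of Hecke eigenvalues, and so has a Galois representation. For a fixed tame level only finitely many semisimple residual representations occur.

**Lemma 2.1.** *Suppose that $\kappa_i$ is generic and $v(X_i)>0$. Suppose that $X_i$ is also the $U_p$-eigenvalue of an overconvergent elliptic eigenform of weight $\kappa_i$ whose tame character is trivial at $p$. Then the two residual representations, restricted to $G_{F_{\mathfrak p_i}}=G_{\mathbf Q_p}$, have the same semisimplification up to twist.*

*Proof.* Classical points are dense in both eigenvarieties. Apply the global triangulation theorem [12, Theorem 6.3.13]. Since the difference of the Sen weights is not an integer, each local representation has the semisimplification of one whose $(\varphi,\Gamma)$-module is an extension of $\mathcal R(\delta_2)$ by $\mathcal R(\delta_1)$, with the interpolated parameters. Thus $v(\delta_1(p))=v(X_i)$, and $\delta=\delta_1/\delta_2$ satisfies
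$$\delta(p)=X_i^2,\qquad \delta(x)=\kappa_i(x)/x\quad(x\in\mathbf Z_p^\times).$$
The extension is étale and $v(X_i)>0$, so it does not split. By [8, Théorème 0.2], the extension group has dimension one unless $\delta$ is $x^{-j}$ or $|x|x^{j+1}$ with $j\ge0$, and genericity excludes these. Hence the two modules are twists of each other. $\square$

Fix a character $\chi_1$ of $\mathbf Z_p^\times$ of order $p$. For $j\ge1$ put
$$\kappa^{(j)}=x^{j+1}\chi,\qquad\chi=\chi_1\omega^{k_0-j-1}.$$
This is a point of $W$ with $v(w)=1/(p-1)$.

**Lemma 2.2.** *Fix $C_1>0$. Let $J\subset\{1,\dots,d\}$, and let $j_1,\dots,j_d$ be positive multiples of $p-1$. The number of eigensystems of weight $(\kappa^{(j_i)})_i$ with*
$$j_i<v(\lambda_i)\le j_i+C_1\quad(i\in J),\qquad v(\lambda_i)\le C_1\quad(i\notin J)$$
*is bounded independently of the $j_i$.*

*Proof.* Fix $i\in J$ and put $j=j_i$. By Bol's identity and $\omega^j=1$, the operator $\Theta_i=(\partial/\partial z_i)^j$ maps to the space in which $\kappa_i$ is replaced by $\kappa_ix^{-2j}$. It satisfies $\Theta_iU_i=p^jU_i\Theta_i$, and it commutes with the other $U_{i'}$. Its kernel consists of the forms whose values are polynomials of degree less than $j$ in $z_i$.

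We claim that eigenvalues of $U_i$ on this kernel have slope at most $j$. If the factor $\chi(d_i)$ is omitted, the action on these polynomials extends to $\mathrm{GL}_2(\mathbf Q_p)$. Using the extended action, put $(\varphi\cdot\gamma)(g)=\varphi(g\gamma^{-1})|\gamma$. The operator $U'\varphi=\sum_{b=0}^{p-1}\varphi\cdot\left(\begin{smallmatrix}1&b\\0&p\end{smallmatrix}\right)$ does not increase the supremum norm. We have
$$u_l\begin{pmatrix}1&b\\0&p\end{pmatrix}=p\begin{pmatrix}1-plb&b\\-p^2l^2b&1+plb\end{pmatrix}\begin{pmatrix}1&0\\pl&1\end{pmatrix},$$
and $\sum_b\chi(1+plb)^{-1}=0$ for $l\ne0$. Therefore $U'U_i=p^jS_i$, which proves the claim.

It follows that $\prod_{i\in J}\Theta_i$ is injective on the generalized eigenspaces being counted. Their images have $U$-slope at most $dC_1$. The new weights are products of $\chi_1$ with $\mathbf Z_p$-weights, so they lie in a compact set. The number of slopes at most $dC_1$ is locally constant on this set, and hence bounded. $\square$

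## 3. Simple slopes of the ghost series

We use the ghost theorem in the following form. See [14, Theorems 1.3 and 8.7], together with the dimension formulas of [13, §4].

**Theorem 3.1** (Liu–Truong–Xiao–Zhao). *Let $p\ge11$. Let $\bar r$ be an absolutely irreducible modular mod $p$ representation of $G_{\mathbf Q}$, of tame level $\Gamma_1(N')$ with $p\nmid N'\phi(N')$. Suppose that its restriction at $p$ is a sum of two characters whose ratio on inertia is $\omega^{a+1}$, with $2\le a\le p-5$. Let $C(w,T)$ be the Fredholm determinant of $U_p$ on the $\bar r$-part of the overconvergent forms, over the weight disc determined by $\det\bar r$.*

*There is an integer $m\ge1$, and there are integers $c\in\{0,1\}$ and $0\le t_1<t_2\le p+1-c$ depending only on the restriction of $\bar r$ to inertia, with $t_2-t_1\in\{a+2,p-1-a\}$, for which the following holds. Put*
$$u(t)=\Bigl\lfloor\frac{t-t_1}{p+1}\Bigr\rfloor+\Bigl\lfloor\frac{t-t_2}{p+1}\Bigr\rfloor+2,\qquad u^*(t)=2(t+c)-u(t),$$
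$$g_n(w)=\prod_{t\ge0}(w-w_t)^{\max\{0,\ \min(n-u(t),\,u^*(t)-n)\}},\qquad G(w,T)=\sum_{n\ge0}g_n(w)T^n.$$
*Then at every $w$ the nonzero slopes of $C(w,T)$ are those of $G(w,T)$, each repeated $m$ times. For integers $t\ge0$, the $p$-new forms in weight $w_t$ span a space of dimension $m(u^*(t)-u(t))$.*

Given $k_0$, choose $a\in\{3,4\}$ with $a\equiv k_0\pmod 2$. Choose a prime $q>3$ with $q\equiv3\pmod4$ and $q\equiv-4\pmod p$. Then $p=\mathfrak p\bar{\mathfrak p}$ splits in $K=\mathbf Q(\sqrt{-q})$, and $p\nmid q-1$. Let $\mathfrak p$ be the prime singled out by $v$.

For a positive integer $j\equiv(k_0+a)/2\pmod{p-1}$, choose a Hecke character $\psi$ of $K$ with
$$\psi((x))=x^j\,\chi(x\bmod\bar{\mathfrak p}^2)\,\eta(x\bmod\sqrt{-q}).$$
Here $\chi$ is as in $\kappa^{(j)}$, and $\eta$ is the character of order at most two with $\eta(-1)=(-1)^{k_0-1}$. Let $\theta$ be a finite order character of the anticyclotomic $\mathbf Z_q$-extension of $K$. The theta series of $\psi\theta$ has weight $\kappa^{(j)}$. Its tame level is a power of $q$, and its tame character is trivial at $p$. Its $U_p$-eigenvalue is $\psi(\mathfrak p)\theta(\mathfrak p)$, which has slope $j$.

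The residual representation $\bar r_\theta$ of this form restricts on inertia to $\omega^j\oplus\omega^{k_0-1-j}$. The ratio of these characters is $\omega^{a+1}\ne1$. So the induced representation $\bar r_\theta$ is absolutely irreducible, and Theorem 3.1 applies. Let $C_\theta$ be the corresponding Fredholm determinant. The series $G$ is the same for all $j$ and $\theta$, and we fix it from now on.

Since $\mathfrak p$ is split, it is finitely decomposed in the anticyclotomic extension. Thus $\theta(\mathfrak p)$ runs through all $q$-power roots of unity. Twisting by $\theta$ multiplies the ratio of the two local characters by an unramified character with value $\theta(\mathfrak p)^{2}$. For each $j$ we may therefore choose an infinite set of $\theta$ for which the $\theta(\mathfrak p)$ are distinct and the $\bar r_\theta|_{G_{\mathbf Q_p}}$ are pairwise inequivalent up to twist. We call the resulting set of series $C_\theta$ a *test family*.

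Let $\sigma_1(w)\le\sigma_2(w)\le\cdots$ be the slopes of $G(w,T)$, and put $\gamma_n=v(g_n(w))$. Write $\gamma''(i)=\gamma_{i+1}-2\gamma_i+\gamma_{i-1}$, and let $\delta_b$ be the indicator function of the integer $b$. For $t<0$, none of $u(t)$, $u^*(t)$, $t+c$ is positive. Hence, for $i\ge1$ and $w$ different from all $w_t$,
$$\gamma''(i)=\sum_{t\in\mathbf Z}v(w-w_t)\bigl(\delta_{u(t)}+\delta_{u^*(t)}-2\delta_{t+c}\bigr)(i).\tag{3.1}$$
By our choice of $a$, the function $u$ takes every integer value at least five times. Also
$$u(t+p+1)=u(t)+2,\qquad |u(t)-2t/(p+1)|\le2.\tag{3.2}$$

Put $e_n=\deg g_n-\deg g_{n-1}$. The same computation gives
$$e_{n+1}-e_n\ge3,\qquad e_{n+2p}-e_n=p(p+1)+(p+1)-4p=(p-1)^2.$$
On the annulus $A=\{1/p<v(w)<1\}$ we thus have $\sigma_n=e_nv(w)$, and all slopes are simple. The theta series show that every $j$ as above is a slope of $G$ on the circle $v(w)=1/(p-1)$. Fix such a $j_0\ge p-1$ whose index $n_0$ is at least $2$. We call the indices $n=n_0+2pl$, $l\ge0$, *special*. On this circle they have slopes $j=j_0+(p-1)l$.

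Let $\Omega_n$ be the connected component containing $A$ of the open subset of $W$ where $\sigma_{n-1}<\sigma_n<\sigma_{n+1}$. On $\Omega_n$ the function $b_n=g_n/g_{n-1}$ is a unit, and $\sigma_n=v(b_n)$.

Let $\tau\in\mathbf Z_p$ and let $H$ be a positive integer. Let $P$ be the least power of $p$ exceeding $4H+2p$. Call a special index $n$ *good for $(\tau,H)$* if
$$n-c-\tau\equiv\tfrac12(P+1)+e\pmod P\quad\text{for some integer } |e|\le p.$$
The first good index, and the gaps between consecutive ones, are $O(H)$. Let $\xi_r$ be the Gauss point of the disc $v(w-w_\tau)\ge r$.

**Lemma 3.2.** *Let $n$ be good for $(\tau,H)$.*

(a) *The point $\xi_H$ lies in $\Omega_n$.*

(b) *If $\tau\in\mathbf Z$, $H\ge|\tau|+3$ and $n>u^*(\tau)$, then $w_\tau$ lies in $\Omega_n$.*

*Proof.* We show that $\sigma_n$ is simple along the path from $A$ to the given point. Work at $\xi_r$ with $1\le r<\infty$. There $v(w-w_t)=1+\mu(t)$, where $\mu(t)=\min\{r-1,v(t-\tau)\}$.

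Let $E_l$ be the height of $(l,\gamma_l)$ above the line through the points with indices $n-1$ and $n$. It suffices to prove $E_l\ge1$ for $l\ne n-1,n$. For $y\ge1$, let $I_y$ denote either $\{n,\dots,n+y-1\}$ or $\{n-y,\dots,n-1\}$. Then $E_l$ is a nonempty sum of terms $\sum_{i\in I_y}\gamma''(i)$, in which all $i$ are positive.

We first check that
$$\sum_{i\in I_y}v(i-c-\tau)\le y\qquad(y\le2H).\tag{3.3}$$
Modulo $P$, the numbers $2(i-c-\tau)$ are congruent to $y$ consecutive odd integers of absolute value less than $2y+2p<P$. So they have the same valuations as these integers. If $y\le p$, at most one is divisible by $p$, and none by $p^2$. If $y>p$, their absolute values are less than $4y$, and the sum is at most $\sum_{f\ge1}8y/p^f\le y$.

In case (a) we have $r\le H$. For $y>2H$,
$$\sum_{i\in I_y}\mu(i-c)\le\sum_{f=1}^H(y/p^f+1)\le y.$$
By (3.3), the bound $y$ then holds for all $y$. Now (3.1) gives $\gamma''(i)\ge3-2\mu(i-c)$. Therefore $\sum_{I_y}\gamma''\ge y$, as required.

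In case (b) the negative terms of (3.1) can be arbitrarily large, so we pair them with positive ones. For $t\equiv\tau\pmod p$ put
$$t'=\tau+\frac{p+1}{2}(t-\tau),\qquad t''=\tau+\frac{p+1}{2p}(t-\tau).$$
Both maps are injective, and $\mu(t')=\mu(t)\le1+\mu(t'')$. Hence on positive integers
$$\gamma''\ge3+\sum_{t\equiv\tau\ (p)}\mu(t)D_t,\qquad D_t=\delta_{u(t')}+\delta_{u^*(t'')}-2\delta_{t+c}.$$
By (3.2), $u(t')-u(t'')=(p-1)(t-\tau)/p$, and
$$u(t')+u^*(t'')=2(t+c),\qquad |u(t')-t-c|\le|\tau|+3\le H.$$
Thus $D_t$ is the second difference of a nonnegative tent function centred at $t+c$, of half-width at most $H$. Unless $n-H\le t+c\le n+H-1$, this tent vanishes at $n-1$ and $n$, and its contribution to $E_l$ is nonnegative. For the remaining $t$, discard the positive part of $D_t$ and apply (3.3). Again $E_l\ge1$.

Finally, $g_{n-1}$ and $g_n$ do not vanish at $w_\tau$, because $n>u^*(\tau)$. So the inequalities persist as $r\to\infty$. $\square$

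## 4. Barriers

Let $\Omega\subset W$ be connected and open. A nonconstant analytic function on $\Omega$ is an open map. If it is bounded by one, its image therefore misses the Gauss point and lies in a single residue disc. Applying this to the coefficients of a characteristic polynomial gives the following principle.

(4.1) *Let $Q\in\mathcal O(\Omega)[X]$ be monic, and let $y$ be an analytic function on $\{Q=0\}$ with $|y|=1$. Then the multiset of residues of $y$ at the roots of $Q(w,X)$ is independent of $w$, and $Q$ factors over $\mathcal O(\Omega)$ according to these residues.*

We consider functions of the two forms
$$y=X/b\qquad\text{and}\qquad y=(X-\pi/X)/b,$$
where $b\in\mathcal O(\Omega)^\times$ and $\pi$ is a nonzero constant.

A *basic affinoid* $V$ is a closed disc with finitely many of its maximal open subdiscs removed. Its reduction $\bar V$ is open in the affine line. Let $V\to\Omega$ be either an inclusion or the constant map to a weight. On $V$ we have $v(b)=v(\beta)$ for a constant $\beta$. Let $\bar b$ be the reduction of $b/\beta$. The locus $|y|=1$ in $V\times\mathbf G_m$ is covered by one or two *charts* $|Y|=1$, as in the following table.

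| Case | Coordinate $Y$ | Reduction $\bar y$ |
|---|---|---|
| first form | $X/\beta$ | $Y/\bar b$ |
| second form, $2v(\beta)<v(\pi)$ | $X/\beta$, and $\beta X/\pi$ | $Y/\bar b$, and $-1/(\bar bY)$ |
| second form, $2v(\beta)=v(\pi)$; take $\beta=\sqrt\pi$ | $X/\beta$ | $(Y-Y^{-1})/\bar b$ |
| second form, $2v(\beta)>v(\pi)$ | $(X\pm\sqrt\pi)/\beta$ | $2Y/\bar b$ |

**Definition 4.1.** The function $y$ is a *barrier* over $\Omega$ if there are a test family $\{C_\theta\}$ and distinct elements $\epsilon_\theta\in\overline{\mathbf F}_p^\times$ with the following property. For every $V\to\Omega$ as above, every chart and every $\theta$, there is a monic $Q_\theta\in\mathcal O(V)[Y]$ with coefficients bounded by one such that:

1. its roots give reciprocal zeros $X$ of $C_\theta$ with $v(X)>0$;
2. the zero set of its reduction is exactly the curve $\bar y=\epsilon_\theta$ in $\bar V\times\mathbf G_m$.

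**Lemma 4.2.** *If $n$ is special, then $X/b_n$ is a barrier over $\Omega_n$.*

*Proof.* Take the test family for the integer $j$ corresponding to $n$. By Theorem 3.1 and Weierstrass factorization, the reciprocal zeros of $C_\theta$ of slope $\sigma_n$ are the roots of a monic polynomial over $\mathcal O(\Omega_n)$. At $\kappa^{(j)}\in A$ one of them is $\psi(\mathfrak p)\theta(\mathfrak p)$. Let $\epsilon_\theta$ be the residue of $X/b_n$ at this root. These residues are distinct, and (4.1) supplies the required factor. $\square$

A *window* over $\Omega$ is a subset of $\Omega\times\mathbf G_m$ defined by finitely many conditions $v(y)\le0$ or $v(y)>0$, where each $y$ is a barrier over $\Omega$. We require one of the conditions to be an upper bound $v(X/b)\le0$. Given a window over $\Omega^{(i)}\subset W_i$ for each $i$, an eigensystem of weight $(w^{(i)})_i$ lies in the corresponding *box* if each $(w^{(i)},X_i)$ lies in the $i$-th window.

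**Proposition 4.3.** *The number of eigensystems in a box is the same at all weights of $\prod\Omega^{(i)}$. If all coordinates but one are fixed at generic weights, then $\det(1-TU)$ on the box is a polynomial whose coefficients are analytic in the remaining coordinate and bounded by one.*

*Proof.* Joint eigenvalues vary continuously with the weight. So the number in question is locally constant for the $p$-adic topology on weights. It is therefore enough to move one coordinate, with the others fixed and generic.

Locally in that coordinate, take a slope decomposition over an affinoid $V_0$ whose finite part $M$ contains the box. After decomposing $M$, we may assume that the $S_i$ act by scalars. Fix an index $i$ and a barrier $y$ at $\mathfrak p_i$. The map $V_0\to\Omega^{(i)}$ is an inclusion or is constant. Let $f(X)\in\mathcal O(V_0)[X]$ be the characteristic polynomial of $U_i/\sqrt{s_i}$ on $M$.

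We claim that $y$ maps no point $\zeta$ of $\{f=0\}$ to the Gauss point. Suppose that it does. The residue of $y(\zeta)$ is then transcendental over $\overline{\mathbf F}_p$. So the image $\xi\in V_0$ of $\zeta$ is the Gauss point of a disc of rational radius. Choose a basic affinoid $V\subset V_0$ with Gauss point $\xi$. The non-generic weights are compact, so they meet only finitely many maximal open subdiscs. We may thus assume that the $i$-th weight is generic at every weight of $V$.

Take the chart containing $\zeta$, and scale $f$, as a polynomial in $Y$, to have Gauss norm one. The curve $\bar f=0$ in $\bar V\times\mathbf G_m$ has a component on which $\bar y$ is nonconstant. For all but finitely many $\theta$, the curve $\bar y=\epsilon_\theta$ therefore meets $\bar f=0$ and has no component in common with it. For such $\theta$, consider the norm of $f$ from $\mathcal O(V)[Y]/(Q_\theta)$ to $\mathcal O(V)$. Its reduction is nonzero and vanishes somewhere on $\bar V$. Hence the norm has a zero in $V$, and at that weight $f$ and $Q_\theta$ have a common root.

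By Lemma 2.1, $\bar r_\theta|_{G_{\mathbf Q_p}}$ is then a twist of one of the finitely many semisimple local residual representations occurring on $B$. This cannot hold for infinitely many members of a test family. The claim follows.

In the affine line minus its Gauss point, the sets $v(y)>0$ and $v(y)\le0$ are both open. So the box is open and closed in the spectrum of the algebra generated by the $U_i$ on $M$. It cuts out a direct summand of $M$. These summands glue to a vector bundle on the connected domain of the moving coordinate, and both assertions follow. $\square$

## 5. Eigenvalues in a fixed weight

For special indices $n<n'$, let $\mathcal I(n,n')$ be the window $\sigma_n<v(X)\le\sigma_{n'}$ over $\Omega_n\cap\Omega_{n'}$. This domain is connected, because $W$ is a tree. We also allow $n=0$, which means that there is no lower bound and that $\Omega_0=W$.

**Proposition 5.1.** *The box with windows $\mathcal I(n_i,n_i')$ contains $O\bigl(\prod_i(n_i'-n_i)\bigr)$ eigensystems.*

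*Proof.* By Proposition 4.3 we may count with all coordinates in the annuli $A$. There every special index gives a barrier. After subdividing, it suffices to bound a box each of whose windows is $\mathcal I(0,n_0)$ or $\mathcal I(n,n+2p)$.

On the circle $v(w)=1/(p-1)$, these windows are $v(X)\le j_0$ and $j<v(X)\le j+p-1$, where $j\ge p-1$. For a window of the second kind, move the coordinate to $\kappa^{(j')}$, where $j'$ is the largest multiple of $p-1$ not exceeding $j$. For a window of the first kind, move it to $\kappa^{(p-1)}$. Lemma 2.2, with $C_1=j_0+2p$, bounds the count. $\square$

*Proof of Theorem 1.3.* In the $i$-th disc write $k_i=k_0+(p-1)\tau$ and put $H=|\tau|+3$. Let $n_1<n_2<\cdots$ be the good indices for $(\tau,H)$ which exceed $u^*(\tau)$. By Lemma 3.2(b), $w_\tau$ lies in every $\Omega_{n_l}$. The index $n_1$ and all gaps $n_{l+1}-n_l$ are $O(|k_i|+1)$.

The slopes $\sigma_{n_l}(w_\tau)=v(b_{n_l}(w_\tau))$ are strictly increasing integers. So an interval of length one meets at most two of the windows $\mathcal I(0,n_1),\mathcal I(n_1,n_2),\dots$. A unit cube is thus covered by $2^d$ boxes, and Proposition 5.1 gives the stated bound.

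The space $S_\kappa$ is defined over $\mathbf Q_p$, and Galois conjugation preserves the $v(\lambda_i)$. Hence each system of Hecke eigenvalues of finite slope has $O(\prod(|k_i|+1))$ conjugates. There are only finitely many extensions of $\mathbf Q_p$ of bounded degree. This proves the last assertion. $\square$

## 6. Variation with the weight

Near a classical weight $w_t$, the $p$-new forms produce a long side of the Newton polygon, and barriers of the first form do not subdivide it. We subdivide it with barriers of the second form.

**Proposition 6.1.** *Let $H$ be a sufficiently large integer and let $0\le t<p^H$ be an integer. Put $D=\{v(w-w_t)>H\}$ and $D^*=D\setminus\{w_t\}$. There are finitely many disjoint windows over $D^*$ which cover the region $v(X)\le p^{H-3}$ and have the following property. Over some annulus $H<v(w-w_t)<H+\varepsilon$, each is contained in the union of at most two windows $\mathcal I(n,n')$ with $n'-n=O(H)$. At a $\mathbf Z_p$-weight, the windows are stable under Galois conjugation and under $X\mapsto-X$.*

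*Proof.* We use the good indices for $(t,H)$. Write $u=u(t)$, $u^*=u^*(t)$ and $r=v(w-w_t)$.

**Step 1: barriers of the first form.** By (3.2), for $n\le p^{H-1}$ the polynomial $g_n$ has no zero in $D$ other than $w_t$. For these $n$,
$$\gamma_n(\xi_H)-\gamma_{n-1}(\xi_H)=\tfrac12(p-1)n+O(H).\tag{6.1}$$
Indeed, the zeros of $g_n/g_{n-1}$ are the $w_{t'}$ with $t'$ in an interval of length $(p-1)n/2+O(1)$. The poles are given by an interval of length $(p-1)n/(2p)+O(1)$. The sum of $\min\{H,1+v(t'-t)\}$ over an interval of length $\ell=O(p^H)$ is $\ell p/(p-1)+O(H)$. This gives (6.1).

Let $n\le p^{H-1}$ be good, with $n\le u$ or $n>u^*$. Then $\gamma_{n-1}$ and $\gamma_n$ are constant on $D\cup\{\xi_H\}$, while every $\gamma_l$ is at least its value at $\xi_H$. By Lemma 3.2(a), $D\subset\Omega_n$.

If $t\ge p^{H-2}$, then $u\ge p^{H-3}$, and the good indices up to $p^{H-3}$ already give the required windows. Suppose that $t<p^{H-2}$, and use all the indices of the preceding paragraph. Only one window can be too large. It is $\mathcal I(n_-,n_+)$, where $n_-\le u$ and $n_+>u^*$ are the nearest good indices; we put $n_-=0$ if there is none. We may assume that $t/H$ exceeds a large constant, since otherwise $n_+-n_-=O(H)$.

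**Step 2: following the test eigenvalues into $D^*$.** Put $\pi=p^{k_0-2+(p-1)t}$ and $s_*=v(\pi)/2$, and consider
$$y_0=\frac{X-\pi/X}{w-w_t}.$$
Let $n'$ be the last good index not exceeding $u^*$. By (6.1), there is a constant $C_2$ such that every good $n$ with $u+C_2H\le n\le t-C_2H$ satisfies, at $\xi_H$,
$$2s_*-\sigma_{n'}<\sigma_n<s_*.\tag{6.2}$$
Fix such an $n$, and let $\eta_n$ be the integer $\sigma_n(\xi_H)-H$. We will show that $y=p^{-\eta_n}y_0$ is a barrier over $D^*$.

Take the test family belonging to $n$. The part of $C_\theta$ with slopes in $(\sigma_{n_-},\sigma_{n_+}]$ comes from a vector bundle on $D$ of rank $m(n_+-n_-)$. At $w_t$ it contains the $p$-new forms, on which $U_p^2=\pi$. So $U_p-\pi U_p^{-1}$ has rank at most
$$e=m(u-n_-)+m(n_+-u^*)$$
at $w_t$. Its minors of size $i$ vanish there to order at least $i-e$. Therefore
$$\Phi(w,Z)=(w-w_t)^e\det\Bigl(1-Z\,\frac{U_p-\pi U_p^{-1}}{w-w_t}\Bigr)=\sum_i\Phi_i(w)Z^i$$
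has coefficients analytic on $D$.

On a thin annulus $H<r<H+\varepsilon$, the slopes $\sigma_l$ with $n_-<l\le n_+$ are affine functions of $r$, with derivatives in $[-1,1]$. The good slopes remain simple, (6.2) still holds, and $\sigma_n=\eta_n+r$. For an eigenvalue $X$ we have
$$v(y_0)=\min\{v(X),\,2s_*-v(X)\}-r\qquad\text{if }v(X)\ne s_*,\tag{6.3}$$
and this is nonincreasing in $r$. If $v(X)=s_*$, then $v(y_0)\ge s_*-r>\eta_n$. After shrinking the annulus, the numbers $i_1<i_2$ of eigenvalues with $v(y_0)<\eta_n$ and with $v(y_0)\le\eta_n$ are constant.

Sum $v(y_0)$ over either of these two sets of eigenvalues, and differentiate in $r$. The derivative of $\gamma_l$ is the multiplicity of $w_t$ in $g_l$. So the eigenvalues with $v(X)<s_*$ contribute exactly $-m(u-n_-)$. Those with $v(X)>\sigma_{n'}$ all occur, by (6.2), and they contribute exactly $-m(n_+-u^*)$. The others contribute at most zero. The total is at most $-e$, so $v(\Phi_{i_1})$ and $v(\Phi_{i_2})$ are nonincreasing in $r$.

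The derivative of such a valuation counts the zeros in the enclosed disc. Hence $\Phi_{i_1}$ and $\Phi_{i_2}$ have no zeros in $D$, and their valuations are constant. By the maximum principle, the inequalities for the other coefficients extend from the annulus to $D$. Thus $[i_1,i_2]$ is a side of slope $\eta_n$ of the Newton polygon of $\Phi$ throughout $D$. The eigenvalues with $|y|=1$ are therefore the roots of a monic polynomial over $\mathcal O(D^*)$.

On the annulus these roots include the eigenvalues of slope $\sigma_n$. At those eigenvalues, the residues of $y$ and $X/b_n$ differ by a factor independent of $\theta$. By Lemma 4.2 and (4.1), we obtain distinct residues $\epsilon_\theta$ and monic factors $Q_\theta\in\mathcal O(D^*)[X]$ of positive degree, all of whose roots have $\bar y=\epsilon_\theta$.

**Step 3: every chart contains roots.** Put $b=p^{\eta_n}(w-w_t)$, $Q=Q_\theta$ and $\ell=\deg Q$. The functions $Q(w,0)$ and $Q(w,\sqrt\pi)$ are units on $D^*$, so their valuations are affine in $r$.

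When $v(b)>s_*$, all roots have valuation $s_*$. Hence $v(Q(w,0))=\ell s_*$ everywhere. When $v(b)<s_*$, the roots have valuation $v(b)$ or $2s_*-v(b)$, and it follows that each chart contains half of them. In that range $v(Q(w,\sqrt\pi))=\frac\ell2(v(b)+s_*)$. This formula persists for $v(b)>s_*$, where it says that exactly half of the roots lie in the chart about $\sqrt\pi$. In each of these charts, the reduction of the corresponding factor vanishes exactly on $\bar y=\epsilon_\theta$.

On the circle $v(b)=s_*$, the function $\bar b$ is a coordinate on the reduction, and the curve $Y^2-\epsilon_\theta\bar bY-1=0$ is irreducible. So the reduction of $Q$, made monic in $Y$, is a power of this polynomial. This remains true after pullback to any $V$. Thus $y$ is a barrier.

**Step 4: the windows.** Cut $\mathcal I(n_-,n_+)$ by the conditions $v(y_0)\le\eta_n$, for all $n$ as in Step 2. By (6.1) and (6.3), over a thin annulus each resulting window confines $\min\{v(X),2s_*-v(X)\}$ to an interval of length $O(H)$. So it confines $v(X)$ to at most two such intervals. By (6.1), each of these lies between the slopes of two good indices at distance $O(H)$. The annulus lies in the corresponding sets $\Omega_n$ when $\varepsilon$ is small, by Lemma 3.2(a).

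Finally, all our conditions involve only $w$, $v(X)$ and $v(X^2-\pi)$. This gives the last assertion. $\square$

*Proof of Theorem 1.4.* Choose $H=O(\log h)$ large enough for Proposition 6.1, with $p^{H-3}\ge h$. Each coordinate of $\kappa$ lies in one of the discs $D_i$ of that proposition. Form all boxes from the windows so obtained. Since every $v(\lambda_i)$ is nonnegative, they cover the eigensystems of $U$-slope at most $h$. Move the coordinates to the thin annuli by Proposition 4.3, and apply Proposition 5.1. This shows that every box contains at most $\Delta=O(H^d)$ eigensystems.

At a $\mathbf Z_p$-weight in $\prod D_i^*$ each box is Galois stable. So the eigenvalues in question have degree at most $\Delta$. The elements of degree at most $\Delta$ form a closed set. By continuity the bound also holds at the remaining $\mathbf Z_p$-weights.

Now let $\kappa'$ be any weight whose coordinates differ from those of $\kappa$ by elements of valuation greater than $H+\Delta h$. A small perturbation does not change the slopes at most $h$. So we may assume that all coordinates of both weights are generic, and then change one coordinate at a time.

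On each box, $\det(1-TU)$ has degree at most $\Delta$. Its coefficients are analytic and bounded by one on $D_i^*$, so they extend to $D_i$. Their values at the two weights therefore differ by elements of valuation greater than $\Delta h$. The part of the Newton polygon with slopes at most $h$ is the same at both weights. Since $H+\Delta h=O(h\log^dh)$, the theorem follows. $\square$

## 7. Zeros and poles of the unit root L-function

Let $\mathcal H_1,\dots,\mathcal H_d$ be the rank two summands of the first $\ell$-adic cohomology of the universal family over $\mathcal X$. For integers $k_i\ge3$ of the same parity, put $\mathcal V_{\mathbf k}=\bigotimes\mathrm{Sym}^{k_i-2}\mathcal H_i$.

We need the following consequence of the known cohomology of Hilbert modular varieties; see [3] for the cuspidal part and [11, 16] for the boundary. There are an integer $f\ge1$ and a level prime to $p$, both independent of $\mathbf k$, such that every Frobenius eigenvalue $\gamma$ on $H_c^*(\mathcal X_{\overline{\mathbf F}_p},\mathcal V_{\mathbf k})$ satisfies
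$$\gamma^f\in\{1,p,p^2,\dots\}\qquad\text{or}\qquad\gamma^f=(\alpha_1\cdots\alpha_d)^f.\tag{7.1}$$
Here $\alpha_i$ is a root of the Hecke polynomial at $\mathfrak p_i$ of a cuspidal Hilbert eigenform of that level and of weight $\mathbf k$. The polynomial is normalized so that the product of its roots is $p^{k_i-1}$ times a root of unity.

Choose a totally real quadratic extension $F'/F$ in which $p$ splits completely. Let $B$ be the quaternion algebra over $F'$ ramified exactly at the $2d$ infinite places. For $J\subset\{1,\dots,d\}$, let $\mathbf k(J,n)$ be the weight with entries $n$ for $i\in J$ and $n+2$ for $i\notin J$. We use the same notation for its pullback to $F'$.

Base change and the Jacquet–Langlands correspondence carry the eigenforms of weight $\mathbf k(J,n)$ to $B$, with tame level bounded independently of $n$. To reach the normalization of Section 2, twist by a power of the pro-$p$ part of the cyclotomic character and by a finite order character depending only on $J$. The first twist changes neither the tame level nor the eigenvalues of the $U_i$. After enlarging $f$, the second alternative in (7.1) therefore gives
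$$\gamma^{2f}=\lambda^f\quad\text{for an eigenvalue $\lambda$ of $U$ on }S_{\mathbf k(J,n)}.\tag{7.2}$$
If $d$ is even, one can instead take $B$ over $F$ itself, with $\gamma^f=\lambda^f$.

Fix a residue class modulo $p-1$. Its integers lie in a closed unit disc with coordinate $k$, parametrizing the characters $\omega^{k_0}\langle x\rangle^k$. Over this disc, define the entire series
$$\mathcal D(k,T)=\prod_{i\ge0}(1-p^iT^f)\cdot\prod_J\prod_{\zeta^f=1}\det\bigl(1-\zeta p^{2|J|}T^2U\mid S_{\mathbf k(J,k)}\bigr).$$

By Grosse-Klönne's extension [10] of Wan's theorem, applied to a smooth affine stratification of $\mathcal X^{\rm ord}$, the function $L(\rho^k,T)$ is meromorphic in the two variables $(k,T)$. Using the factorization of Fredholm series ([7, §1.3], [9, §4]), write
$$L(\rho^k,T)=f_1(k,T)/f_2(k,T),$$
where $f_1,f_2$ are entire in $T$, have constant term $1$, and have no common component.

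**Lemma 7.1.** *The series $\mathcal D$ vanishes wherever $f_1f_2$ does.*

*Proof.* Let $n\ge3$ be an integer in our residue class, and put
$$R_n(T)=\prod_JL\bigl(\mathcal X,\mathcal V_{\mathbf k(J,n)},p^{|J|}T\bigr)^{(-1)^{|J|}}.$$
If a rank two operator has eigenvalues $\beta,\beta'$, then
$$\operatorname{tr}\mathrm{Sym}^n-\beta\beta'\operatorname{tr}\mathrm{Sym}^{n-2}=\beta^n+\beta'^n.$$
So the Euler factor of $R_n$ at $x$ is $\prod(1-(\beta_1\cdots\beta_d)^nT^{\deg x})^{-1}$, where $\beta_i$ runs over the two Frobenius eigenvalues on $\mathcal H_i$. Since $p$ splits completely, each $v(\beta_i)/\deg x$ is $0$, $1/2$ or $1$. All the $\beta_i$ are units only when $x$ is ordinary and their product is $\rho(\mathrm{Frob}_x)$. Hence $R_n(T)/L(\rho^n,T)$ is a unit on the disc $|T|<p^{n/2}$. By the Grothendieck trace formula, (7.1) and (7.2), every zero or pole of $L(\rho^n,T)$ in this disc is a zero of $\mathcal D(n,T)$.

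Let $\mathcal Z$ be an irreducible component of $f_1f_2=0$. It is a Fredholm hypersurface, so its image omits only finitely many weights. Choose a point of $\mathcal Z$ over $\mathbf Z_p$, and an affinoid neighbourhood of it which is finite and surjective over a small disc. This neighbourhood has points over arbitrarily large integers $n$ in our class. All but finitely many of them lie on no other component and satisfy $|T|<p^{n/2}$. These are zeros or poles of $L(\rho^n,T)$, so $\mathcal D$ vanishes at them. Therefore $\mathcal D$ vanishes on $\mathcal Z$. $\square$

*Proof of Theorem 1.1.* Let $\gamma$ be a reciprocal zero or pole of slope $s$. By Lemma 7.1, either $\gamma^f$ is a power of $p$, or $\gamma^{2f}=p^{2f|J|}\lambda^f$ for an eigenvalue $\lambda$ of $U$ in weight $\mathbf k(J,k)$. In the latter case $v(\lambda)\le2s$. Theorems 1.3 and 1.4, applied over $F'$, bound the degree of $\lambda$ by $O((|k|+1)^{2d})$ and by $O(\log^{2d}(s+2))$. The degree of $\gamma$ is at most $2f$ times as large. For fixed $k$ the degrees are bounded, so all the $\gamma$ lie in one finite extension of $\mathbf Q_p$. $\square$

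*Proof of Theorem 1.2.* Apply Theorem 1.4 over $F'$ with $h=2s+2$. If $C$ is large enough, the slopes of $\mathcal D(k,T)$ which are at most $s+1$ form a fixed finite set at all weights of the disc $v(k-k_1)\ge m$. By Lemma 7.1, the slopes of $f_1(k,T)$ and $f_2(k,T)$ in this range lie in the same finite set.

The successive slopes of a Fredholm series are continuous functions on this connected disc, in which the weights are dense. So the slopes of $f_1$ and of $f_2$ which are at most $s$ are constant on the disc, with their multiplicities. Subtracting the multiplicities gives $d_t(k_1)=d_t(k_2)$ for all $t\le s$. $\square$
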